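\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathscr M}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Reg}{\mathfrak R}
\newcommand{\Est}{\mathrm{Est}}
\newcommand{\const}{\mathrm{const}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\step}{\operatorname{step}}

\begin{document}

\title{\large\textsc{Optimal Regret for Contextual Convex Bandits by Reduction to Regression}}
\author{Claude}
\date{Autonomous unpublished manuscript}
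\maketitle

\noindent\textbf{Abstract}\,\, We study contextual bandits in which the mean loss is convex in a $d$-dimensional action and belongs to a known class of size $N$. Over a long horizon $n$, the minimax regret is $d\sqrt{n\log N}$ up to factors logarithmic in $d$ and $n$, and this rate is attained by a polynomial-time reduction to online regression. The previous upper bound was $\tilde O(d^2\sqrt{n\log N})$ and had no efficient algorithm. For independent and identically distributed contexts we also obtain regret $\tilde O(d^{1.5}\sqrt{n\log N})$ from only $\tilde O(d)$ calls to an offline regression oracle, such as least squares. Both reductions rest on a Gaussian version of Lattimore's exploration of level sets.

\section{Introduction}

Fix a convex body $\cK\subset\R^d$ that contains the Euclidean unit ball, let $D$ be its diameter, and write $\cG$ for the collection of convex functions $f:\cK\to[0,1]$. Given a space of contexts $\cS$, a \emph{model} is a measurable function $\mu:\cS\times\cK\to[0,1]$ with $\mu(s,\cdot)\in\cG$ for every $s$. The learner knows a class $\cM$ that contains the true model $\mu$. In round $t$ it is shown a context $s_t$, which may depend arbitrarily on the past. It then plays $x_t\in\cK$ and sees a loss $\ell_t\in[0,1]$ with conditional mean $\mu(s_t,x_t)$. The regret is
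\begin{align*}
\Reg_n=\E\left[\sum_{t=1}^n\Big(\mu(s_t,x_t)-\inf_{x\in\cK}\mu(s_t,x)\Big)\right]\,.
\end{align*}
When there are finitely many actions, or the loss is linear in the action, the optimal regret is known and is attained by efficient reductions to regression. For convex losses neither the optimal regret nor such a reduction was known. Our first theorem identifies the optimal regret. Throughout, $\const$ is a universal positive constant that may change from one appearance to the next.

\begin{theorem}\label{thm:minimax}
Let $N\geq2$.
\begin{itemize}
\item[(a)] If $|\cM|\leq N$, then there is a policy such that for all $\mu\in\cM$,
\begin{align*}
\Reg_n\leq\const\cdot d\sqrt{n\log N}\,\log(nD)\,.
\end{align*}
\item[(b)] Let $\cK$ be the unit ball, $d\geq256$, $N\geq(2d)^6$ and $n\geq d^4\log N$. There is a class with $|\cM|\leq N$ and a law for i.i.d.\ contexts such that every policy has, for some $\mu\in\cM$,
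\begin{align*}
\Reg_n\geq\const\cdot d\sqrt{n\log(N)/\log(d)}\,.
\end{align*}
\end{itemize}
\end{theorem}

The problem is unchanged by affine maps, so John's theorem lets us take $D\leq2d$. Since the rate for linear losses is $\sqrt{dn\log N}$, convexity costs a factor of $\sqrt d$, up to logarithms.

Our policies use $\cM$ only through a regression oracle. Its quality is measured by a known number $\Est\geq1$, which may depend on $n$, so infinite classes are allowed. There are two standard kinds.
\begin{itemize}
\item An \emph{online oracle} is given the history and $s_t$ and returns $\bar f_t\in\cG$. Whatever the policy, it guarantees that $\E\sum_{t=1}^n(\bar f_t(x_t)-\mu(s_t,x_t))^2\leq\Est$.
\item An \emph{offline oracle} is given $k\leq n$ i.i.d.\ triples $(s,x,\ell)$ with $\E[\ell\mid s,x]=\mu(s,x)$. It returns a measurable $\hat\mu:\cS\times\cK\to[0,1]$, which need not be convex in the action. It guarantees that $\E\int(\hat\mu-\mu)^2\,d\nu\leq\Est/k$, where $\nu$ is the law of $(s,x)$.
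\end{itemize}
If $|\cM|\leq N$, then the exponentially weighted average of the models is an online oracle with $\Est=2\log N$, because the square loss on $[0,1]$ is $\frac12$-exp-concave \cite[\S3.3]{CL06}. Least squares is an offline oracle with $\Est=\const\cdot\log N$ \cite{ADKLS12}. We call a procedure \emph{efficient} if its running time is polynomial in $n$, $d$ and $D$, with unit cost for calling the oracle, evaluating its output at a point, and projecting onto $\cK$. The degree of the polynomial is large and we have not tried to reduce it.

\begin{theorem}\label{thm:online}
Given an online oracle, there is an efficient policy with
\begin{align*}
\Reg_n\leq\const\cdot d\sqrt{n\,\Est}\,\log(nD)\,.
\end{align*}
\end{theorem}

\begin{theorem}\label{thm:offline}
Suppose that the contexts are i.i.d.\ and that the conditional law of $\ell_t$ depends only on $(s_t,x_t)$. Given an offline oracle, there is an efficient policy that calls it at most $\const\cdot d\log(nD)^{2.5}$ times and has
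\begin{align*}
\Reg_n\leq\const\cdot d^{1.5}\sqrt{n\,\Est}\,\log(nD)^{3.5}\,.
\end{align*}
\end{theorem}

We do not know whether the extra $\sqrt d$ in Theorem~\ref{thm:offline} is necessary for offline oracles. Theorem~\ref{thm:online} implies Theorem~\ref{thm:minimax}(a). It follows in turn from the next result, which gives a single exploratory distribution that works against all convex functions at once.

\begin{theorem}\label{thm:main}
For every $\bar f\in\cG$ and $\tau\in[1/n,1]$ there is a probability measure $\rho$ on $\cK$ such that for all $f\in\cG$,
\begin{align}
\int_\cK f\,d\rho-\inf_{x\in\cK}f(x)\leq\const\cdot d\log(nD)\left(\tau+\frac1\tau\int_\cK(f-\bar f)^2\,d\rho\right)\,.\label{eq:main}
\end{align}
An efficient procedure outputs a sampler for such a measure with probability at least $1-1/n$.
\end{theorem}

To deduce Theorem~\ref{thm:online} we follow Foster and Rakhlin \cite{FR20}. We may assume that $\Est\leq n$. Draw $x_t$ from the measure computed for $\bar f_t$ and $\tau=\sqrt{\Est/n}$, and sum \eqref{eq:main} over $t$ with $f=\mu(s_t,\cdot)$. Rounds in which the procedure fails add at most $1$ to the regret.

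\paragraph{Related work}
For finitely many actions, Foster and Rakhlin \cite{FR20} reduced contextual bandits to online regression, using the inverse gap weighting of Abe and Long \cite{AL99}. Simchi-Levi and Xu \cite{SX22} gave the reduction to offline regression. These results were extended to losses that are linear in the action \cite{FGMZ20,XZ20}. Zhu et al.\ \cite{ZFLM22} made the online reduction efficient for large linear action sets and asked for efficient methods when the dependence on the action is nonlinear. Qin and Zhang \cite{QZ26} give a general offline reduction that applies under a bound on the eluder dimension, or against smoothed benchmarks. For the ordinary regret it needs one distribution that controls the prediction error at every plausible action. This is too much to ask of convex losses, since exponentially many members of $\cG$ can be supported on disjoint caps of the ball.

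For general classes of convex losses, the best previous bound we know of comes from Foster et al.\ \cite{FKQR21}. They combine the main theorem of Lattimore \cite{Lat20} with minimax duality to bound the decision-estimation coefficient of $\cG$. This amounts to \eqref{eq:main} with $d^2$ in place of $d$, and leads to regret $\tilde O(d^2\sqrt{n\log N})$ without an efficient way to find $\rho$. Akhavan et al.\ \cite{ALPT24} treat convex losses that are H\"older continuous in the context.

Without contexts, and with all of $\cG$ as the class, Newton methods with Gaussian exploration have regret $\tilde O(d^{1.5}\sqrt n)$ for stochastic losses \cite{LG23,FHLM24} and, by recent work of Bakhtiari et al.\ \cite{BJLR26}, for adversarial ones. Rajaraman and Han \cite{RH26} prove a lower bound of order $d^{4/3}\sqrt n$ for that problem. These algorithms compete with a single action and do not transfer information between contexts. Finally, Bakhtiari, Lattimore and Szepesv\'ari \cite{BLS25} showed that the information ratio of $\cG$ can be of order $d^2$, up to logarithms, by hiding a narrow valley in a bowl. Theorem~\ref{thm:minimax}(b) uses the same picture. What it adds is a family of polynomial size and a lower bound on the regret itself.

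\paragraph{Comparison to Lattimore \cite{Lat20}}
We take the plan of the proof from that paper. It builds one exploratory distribution for each of a geometric sequence of level sets of $\bar f$. A line of sight argument, which originates with Bubeck and Eldan \cite{BE18}, shows that a convex function with a smaller minimum disagrees with $\bar f$ on one of them. The distributions are then mixed. There they are surface measures on level sets in minimal surface area position. Here they are Gaussians that balance expected loss against entropy, and the line of sight argument is applied to the whole Gaussian at once. This saves a factor of $d$ in the regret and makes the distributions computable. It also yields a descent direction at every Gaussian whose loss is too large, which is what the offline reduction needs.

Some other ingredients are borrowed too. Contracting a distribution towards the comparator is the idea behind the kernels of Bubeck, Lee and Eldan \cite{BLE17}. Handling constraints by a convex extension follows Fokkema et al.\ \cite{FHLM24}, though our extension is different. Our objective is that of Gaussian variational inference, whose convexity is known \cite{CB13}. The offline policy resembles model-based relative entropy search \cite{MORE15} and, for finitely many actions, the policy optimisation studied in \cite{ALRMS26}.

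\paragraph{Preliminaries}
We write $|\cdot|$ for the Euclidean and Frobenius norms, $h_\star=\inf h$, $a_+=\max(a,0)$ and $\sym(Q)=(Q+Q^\top)/2$. For a probability measure $\gamma$, let $\gamma(h)=\int h\,d\gamma$ and $\|h\|_\gamma=\gamma(h^2)^{1/2}$. The vector $Z$ is always a standard Gaussian in $\R^d$. Set
\begin{align*}
G=n^7\,,\qquad L=\sqrt{2\log(2nGD)}\,,\qquad\kappa=\frac1{160L}\,,\qquad\sigma=2De^{-L^2}=\frac1{2n^2G^2D}\,.
\end{align*}
In proving the upper bounds we assume that $n\geq\max(d,320L)$, since they are trivial otherwise.

Let $\cJ=(1-1/n)\cK$, let $\Pi$ be the Euclidean projection onto $\cJ$, and let $\delta(y)=|y-\Pi y|$. The image of a measure $\gamma$ under $\Pi$ is $\Pi\gamma$. The \emph{extension} of $f\in\cG$ is denoted by the corresponding capital letter:
\begin{align*}
F(y)=\min_{x\in\cJ}\big(f(x)+G|y-x|\big)\,,\qquad y\in\R^d\,.
\end{align*}
Proposition~\ref{prop:ext} shows that $F$ is convex and $G$-Lipschitz, has a minimiser in $\cJ$, and satisfies
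\begin{align}
F\geq f\circ\Pi\,,\qquad F\geq G\delta\,,\qquad0\leq F_\star\leq\min(1,f_\star+1/n)\,.\label{eq:ext}
\end{align}
A \emph{Gaussian} is a measure $\gamma=\cN(m,A^2)$ with $A$ symmetric and positive definite. It is \emph{tame} if $\gamma(\delta)\leq n^{-5}$. By \eqref{eq:ext}, this holds whenever $\gamma(F)\leq n^2$ for some extension $F$.

\section{Gaussian exploratory distributions}\label{sec:key}

For a Gaussian $\gamma=\cN(m,A^2)$ and a temperature $\tau>0$, define
\begin{align*}
H(\gamma)=d\log(2D)-\log\det A\qquad\text{and}\qquad\Phi_\tau(F,\gamma)=\gamma(F)+\tau H(\gamma)\,.
\end{align*}
Up to an additive constant, $H$ is the negative entropy. Let $\Theta$ be the set of pairs $\theta=(u,U)$ with $u\in\R^d$, $U\in\R^{d\times d}$ symmetric and $|\theta|=(|u|^2+|U|^2)^{1/2}\leq1/20$. The \emph{neighbours} of $\gamma$ are the laws $\gamma_\theta$ of
\begin{align*}
m+A\big(u+(I+U)Z\big)\,,\qquad\theta\in\Theta\,.
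\end{align*}
They are Gaussians with $H(\gamma_\theta)=H(\gamma)-\log\det(I+U)$. Neighbours are close enough that an estimate of $F$ that is accurate in $L^2(\gamma)$ predicts $\gamma_\theta(F)$ for all $\theta\in\Theta$ (Lemma~\ref{lem:smooth}). We say that $\gamma$ is \emph{$\tau$-stable} for $F$ if
\begin{align*}
\Phi_\tau(F,\gamma_\theta)>\Phi_\tau(F,\gamma)-\kappa\tau\qquad\text{for all }\theta\in\Theta\,.
\end{align*}

The lemma below says that this local property forces $\gamma$ to be nearly optimal globally. The reason is easiest to see on the real line. Suppose that $F$ has a minimiser $x$ with $F(x)$ well below $\gamma(F)$. If $x$ is within a few standard deviations of $m$, then moving $\gamma$ towards $x$ lowers the loss substantially. If $x$ is far away, then a short move gains almost nothing. In that case, however, $F$ is monotone across the bulk of $\gamma$. We can therefore stretch $\gamma$ while moving all of its bulk towards $x$, which gains entropy and does not raise the loss. Either way $\gamma$ is unstable. In $\R^d$ the rays towards $x$ converge, so following them loses entropy in every direction. This is the source of the factor $d$.

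\begin{lemma}\label{lem:key}
Let $f\in\cG$ and $\tau\in[1/n,1]$, and suppose that $\gamma=\cN(m,A^2)$ is $\tau$-stable for $F$. Then $\gamma(F)-F_\star\leq11d\tau$ and $A\succeq\sigma I$. In particular, $H(\gamma)\leq dL^2$.
\end{lemma}

\begin{proof}
Let $\Delta=\gamma(F)-F_\star$ and let $x_\star\in\cJ$ minimise $F$. Fix any $x$ with $|x-x_\star|\leq\tau/G$, so that $F(x)\leq F_\star+\tau$. Write $A^{-1}(x-m)=Rv$ with $R\geq0$ and $|v|=1$.

\paragraph{Step 1: Moving along the line of sight}
Define
\begin{align*}
\lambda=\frac1{40(R+dL)}\,,\qquad Y=m+AZ\,,\qquad W=\frac{x+m}2+\frac{\ip{v,Z}}L\cdot\frac{x-m}2\,.
\end{align*}
The point $W$ lies on the line through $m$ and $x$, and between them when $|\ip{v,Z}|\leq L$. We have
\begin{align*}
(1-2\lambda)Y+2\lambda W=m+A\big(u+(I+U)Z\big)\,,\quad u=\lambda Rv\,,\quad U=\frac{\lambda R}Lvv^\top-2\lambda I\,.
\end{align*}
Since $|u|+|U|\leq2\lambda(R+\sqrt d)\leq1/20$, the pair $\theta=(u,U)$ belongs to $\Theta$.

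\paragraph{Step 2: The change in loss}
Clipping $\ip{v,Z}$ to $[-L,L]$ turns $W$ into a random point of the segment from $m$ to $x$ whose mean is the midpoint. As $F$ is convex and $G$-Lipschitz,
\begin{align*}
\E F(W)\leq\frac{F(x)+F(m)}2+\frac{G|x-m|}{2L}\,\E\big(|\ip{v,Z}|-L\big)_+\,.
\end{align*}
The last expectation is at most $e^{-L^2/2}=1/(2nGD)$. Jensen's inequality gives $F(m)\leq\gamma(F)\leq1+\Delta$, so by \eqref{eq:ext},
\begin{align*}
G|x-m|\leq\tau+GD+G\delta(m)\leq2GD+\Delta\,.
\end{align*}
The second term in the bound on $\E F(W)$ is therefore at most $\tau/2+\Delta/4$. The first is at most $\gamma(F)-\Delta/2+\tau/2$. Using convexity once more,
\begin{align}
\gamma_\theta(F)\leq(1-2\lambda)\gamma(F)+2\lambda\E F(W)\leq\gamma(F)-\lambda\left(\frac\Delta2-2\tau\right)\,.\label{eq:loss}
\end{align}

\paragraph{Step 3: The change in entropy}
Because $\lambda\leq1/40$ and $\lambda R/L\leq1$,
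\begin{align}
\log\det(I+U)\geq d\log(1-2\lambda)+\log\left(1+\frac{\lambda R}L\right)\geq\lambda\left(\frac R{2L}-3d\right)\,.\label{eq:entropy}
\end{align}
Stability, \eqref{eq:loss} and \eqref{eq:entropy} give
\begin{align*}
\lambda\left(\frac\Delta2+\frac{\tau R}{2L}-5d\tau\right)<\kappa\tau=\lambda\left(\frac{\tau R}{4L}+\frac{d\tau}4\right)\,,
\end{align*}
that is, $2\Delta+\tau R/L<21d\tau$. Hence $\Delta\leq11d\tau$ and $|A^{-1}(x-m)|\leq21dL$. For a unit vector $w$, apply the second bound at both points $x=x_\star\pm\tau w/G$ and subtract. This yields $|A^{-1}w|\leq21dLG/\tau\leq1/\sigma$, so $A\succeq\sigma I$ and $H(\gamma)\leq d\log(2D/\sigma)=dL^2$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We choose one Gaussian for each temperature in a geometric grid, identify the functions that each one detects, and mix them with weights inversely proportional to temperature. Efficiency is proved in Appendix~\ref{app:comp}.

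\paragraph{Step 1: One Gaussian for each level}
Let $k=\lfloor\log_2(1/\tau)\rfloor$ and $\tau_j=2^j\tau$ for $0\leq j\leq k$. Choose Gaussians $\gamma_j$ with
\begin{align}
\Phi_{\tau_j}(\bar F,\gamma_j)\leq\inf_\gamma\Phi_{\tau_j}(\bar F,\gamma)+\frac{\kappa\tau_j}2\,,\label{eq:nearmin}
\end{align}
where the infimum over all Gaussians is finite by Lemma~\ref{lem:tame}. Each $\gamma_j$ is $\tau_j$-stable for $\bar F$. Writing $\rho_j=\Pi\gamma_j$, we get from \eqref{eq:ext} and Lemma~\ref{lem:key} that
\begin{align}
\rho_j(\bar f)\leq\gamma_j(\bar F)\leq\bar F_\star+11d\tau_j\,.\label{eq:level}
\end{align}
The right-hand side is at most $n^2$, so $\gamma_j$ is tame. One may think of $\rho_j$ as exploring the level set of $\bar f$ at height $d\tau_j$ above the minimum.

\paragraph{Step 2: Detecting a smaller minimum}
Let $f\in\cG$, and put $\Delta=\bar F_\star-F_\star$ and $e_j=\|f-\bar f\|_{\rho_j}$. We claim that
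\begin{align}
\Delta>12d\tau_j\quad\Longrightarrow\quad e_j\geq\frac{\kappa\tau_j}2\,.\label{eq:detect}
\end{align}
Suppose that $e_j<\kappa\tau_j/2$. Since $n\geq320L$, we have $n^{-2}\leq\kappa\tau_j/2$, so Proposition~\ref{prop:ext} gives $\|F-\bar F\|_{\gamma_j}<\kappa\tau_j$. By Lemma~\ref{lem:smooth}, passing from $\gamma_j$ to a neighbour changes the integral of $F-\bar F$ by at most $\kappa\tau_j/4$. Together with \eqref{eq:nearmin}, this shows that $\gamma_j$ is also $\tau_j$-stable for $F$. Lemma~\ref{lem:key} now gives
\begin{align*}
\bar F_\star\leq\gamma_j(\bar F)\leq\gamma_j(F)+\kappa\tau_j\leq F_\star+12d\tau_j\,,
\end{align*}
which proves \eqref{eq:detect}.

\paragraph{Step 3: Mixing}
Let $\rho=\sum_{j=0}^kq_j\rho_j$, where the probabilities $q_j$ are proportional to $1/\tau_j$. Then $\tau/(2\tau_j)\leq q_j\leq\tau/\tau_j$. Put $e=\|f-\bar f\|_\rho$. If $\Delta>12d\tau$, let $j$ be the largest index with $\Delta>12d\tau_j$. As $\Delta\leq1$ and $\tau_k>1/2$, we have $j<k$ and so $\Delta\leq24d\tau_j$. By \eqref{eq:detect},
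\begin{align*}
e^2\geq q_je_j^2\geq\frac{\kappa^2\tau\tau_j}8\geq\frac{\kappa^2\tau\Delta}{192d}\,.
\end{align*}
In all cases, then, $\Delta\leq12d\tau+192de^2/(\kappa^2\tau)$. Using \eqref{eq:ext} and \eqref{eq:level},
\begin{align*}
\rho(f)-f_\star&\leq\rho(\bar f)-\bar F_\star+\Delta+e+\frac1n\\
&\leq11(k+1)d\tau+12d\tau+\frac{192de^2}{\kappa^2\tau}+e+\tau\,.
\end{align*}
This implies \eqref{eq:main}, because $e\leq\tau+e^2/\tau$ and both $k+1$ and $\kappa^{-2}$ are at most $\const\cdot\log(nD)$. \qed

\section{Proof of Theorem~\ref{thm:offline}}\label{sec:offline}

An offline estimate is reliable only under the distribution that produced its data, so it is unsafe to jump to the exploratory distribution of the estimate. Instead, each context has its own Gaussian, which moves to a neighbour after every batch while the temperature is slowly lowered. The move is supplied by the following lemma, proved in Appendix~\ref{app:comp}.

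\begin{lemma}\label{lem:step}
There is an efficient randomised procedure that takes a Gaussian $\gamma$, a measurable $g:\cK\to[0,1]$ and $\tau\in(0,1]$, and returns a neighbour $\gamma'=\step(\gamma,g,\tau)$ of $\gamma$. If $\gamma$ is tame, then for each $f\in\cG$, with probability at least $1-n^{-2}$,
\begin{align}
\Phi_\tau(F,\gamma')\leq\min_{\theta\in\Theta}\Phi_\tau(F,\gamma_\theta)+\|g-f\|_{\Pi\gamma}+n^{-2}\,.\label{eq:step}
\end{align}
\end{lemma}

\paragraph{The policy}
Let
\begin{align*}
B=12dL^2\,,\quad\beta=\frac\kappa{4B}\,,\quad\tau_k=(1-\beta)^{k-1}\,,\quad b=\sqrt{\frac{n\,\Est}d}\,,\quad n_k=\left\lceil\frac b{\tau_k}\right\rceil\,.
\end{align*}
The rounds are split into consecutive batches of lengths $n_1,n_2,\ldots$, the last of which may be cut short. In a round of batch $k$ with context $s$, the learner uses fresh randomness to compute
\begin{align*}
\gamma_1=\cN(0,\sigma^2I)\,,\qquad\gamma_{j+1}=\step\big(\gamma_j,\hat\mu_j(s,\cdot),\tau_j\big)\quad\text{for }1\leq j<k\,,
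\end{align*}
and draws its action from $\Pi\gamma_k$. If any rounds remain after batch $k$, then the data of that batch alone are passed to the oracle, which returns $\hat\mu_k$.

Let $M\leq n$ be the number of batches. For $j<M$ we have $n_j<n$, and hence $\tau_j>1/n$ because $b\geq1$. Therefore
\begin{align}
M\leq2+\log(n)/\beta\leq\const\cdot dL^5\,,\label{eq:M}
\end{align}
which is the stated bound on the number of oracle calls.

Fix a round in batch $k$ with context $s$. Let $f=\mu(s,\cdot)$ and, for $j<k$, let $e_j=\|\hat\mu_j(s,\cdot)-f\|_{\Pi\gamma_j}\leq1$. In the first two steps we condition on $s$ and the earlier batches.

\paragraph{Step 1: The iterates are tame}
We have $\gamma_1(F)\leq1+G\sigma\sqrt d\leq2$. Every $(u,U)\in\Theta$ satisfies $\log\det(I+U)\leq\tr U\leq\sqrt d/20$. If \eqref{eq:step} holds for the $j$th move, then comparison with $\theta=0$ gives
\begin{align*}
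\gamma_{j+1}(F)\leq\gamma_j(F)+\sqrt d/20+2\leq\gamma_j(F)+n\,.
\end{align*}
So $\gamma_j(F)\leq jn\leq n^2$ as long as no earlier move has failed. By Lemma~\ref{lem:step} and a union bound, with probability at least $1-1/n$ all of $\gamma_1,\ldots,\gamma_k$ are tame and every move satisfies \eqref{eq:step}. The next step takes place on this event.

\paragraph{Step 2: Following the temperature}
Let $\Psi_j=\Phi_{\tau_j}(F,\gamma_j)-F_\star$ and $j<k$. If $\gamma_j$ is $\tau_j$-stable for $F$, then Lemma~\ref{lem:key} gives $\Psi_j\leq(11d+dL^2)\tau_j\leq B\tau_j$. If not, then some neighbour lowers $\Phi_{\tau_j}(F,\cdot)$ by at least $\kappa\tau_j$. Lemma~\ref{lem:tame} shows that $H(\gamma_{j+1})\geq0$, so reducing the temperature does not increase $\Phi$. Hence \eqref{eq:step} implies that
\begin{align*}
\Psi_{j+1}\leq\max(\Psi_j-\kappa\tau_j,\,B\tau_j)+e_j+n^{-2}\,.
\end{align*}
Let $X_j=(\Psi_j-2B\tau_j)_+$. Since $2B(\tau_j-\tau_{j+1})=\kappa\tau_j/2$ and $B\geq\kappa$,
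\begin{align*}
\Psi_{j+1}-2B\tau_{j+1}\leq X_j+e_j-\frac{\kappa\tau_j}2+n^{-2}\leq X_j+\frac{e_j^2}{2\kappa\tau_j}+n^{-2}\,.
\end{align*}
The right-hand side is non-negative, so it also bounds $X_{j+1}$. Moreover $X_1=0$, as $\Psi_1\leq2+dL^2\leq2B$. Summing over $j$, and using \eqref{eq:ext} and $H(\gamma_k)\geq0$,
\begin{align}
(\Pi\gamma_k)(f)-f_\star\leq\Psi_k+\frac1n\leq2B\tau_k+\sum_{j<k}\frac{e_j^2}{2\kappa\tau_j}+\frac2n\,.\label{eq:context}
\end{align}
The errors $e_j$ were not assumed to be small. This matters because the oracle controls them only on average over contexts.

\paragraph{Step 3: Averaging over contexts}
Given $\hat\mu_1,\ldots,\hat\mu_{j-1}$, the triples in batch $j$ are i.i.d. Let $\nu_j$ be the conditional law of their context and action. In the round we have fixed, $\gamma_j$ is computed by the same rule as in batch $j$, from a fresh context and fresh randomness. Conditionally on $\hat\mu_1,\ldots,\hat\mu_j$, the context $s$ and a sample from $\Pi\gamma_j$ therefore have joint law $\nu_j$. It follows that
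\begin{align*}
\E[e_j^2]=\E\int(\hat\mu_j-\mu)^2\,d\nu_j\leq\frac{\Est}{n_j}\leq\frac{\tau_j\Est}b\,.
\end{align*}
By \eqref{eq:context} and Step 1, the expected regret of the round is at most $2B\tau_k+M\,\Est/(2\kappa b)+3/n$. Since $n_k\tau_k\leq2b$, summing over all rounds gives
\begin{align*}
\Reg_n\leq4BMb+\frac{nM\,\Est}{2\kappa b}+3=(48L^2+80L)M\sqrt{dn\,\Est}+3\,.
\end{align*}
Substituting \eqref{eq:M} finishes the proof. \qed

\section{Proof of the lower bound}\label{sec:lower}

We prove Theorem~\ref{thm:minimax}(b). Each context carries a quadratic bowl, which may or may not have a narrow valley in one of polynomially many directions.

\paragraph{Step 1: A small family of valleys}
Let $q\in[d,2d)$ be a power of two. Evaluate a uniformly random polynomial of degree at most five over $\mathbb F_q$ at $d$ distinct points, and apply a balanced map $\mathbb F_q\to\{\pm d^{-1/2}\}$ to each value. The result is a random unit vector $v$ that takes fewer than $(2d)^6$ values and has $6$-wise independent uniform signs. Its moments up to order six agree with those for independent signs, so
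\begin{align*}
\E_v\ip{x,v}^4\leq3|x|^4/d^2\qquad\text{and}\qquad\E_v\ip{x,v}^6\leq15|x|^6/d^3\,.
\end{align*}
Let $R=\sqrt{1+1/d}$ and define, on the unit ball,
\begin{align*}
g_0(x)=|x|^2\,,\qquad h_v(x)=(R-|x-v|)_+^2\,,\qquad g_v(x)=|x|^2-h_v(x)\,.
\end{align*}
The function $t\mapsto t^2-(R-t)_+^2$ is convex and increasing on $[0,\infty)$, and $g_v$ is its value at $t=|x-v|$ plus an affine function of $x$. Hence $g_v$ is convex. Also $-2\leq g_v\leq1$ and $g_v(v)=-1/d$.

Put $r(x)=|x|^2+1/d$ and $w=\ip{x,v}$. Since $R\geq1$,
\begin{align*}
h_v(x)^2\leq(R^2-|x-v|^2)_+^4=(1/d+2w-|x|^2)_+^4\,.
\end{align*}
If $|x|^2\leq2/d$, then the expectation of the right-hand side is at most $8(d^{-4}+16\E_vw^4)\leq1544/d^4$. If $|x|^2>2/d$, then the right-hand side vanishes unless $4w>|x|^2$. It is thus at most $(2w)^4(4w/|x|^2)^2$, whose expectation is at most $3840|x|^2/d^3$. In both cases,
\begin{align}
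\E_vh_v(x)^2\leq2^{12}r(x)/d^3\,.\label{eq:valley}
\end{align}
Call $x$ \emph{$v$-good} if $h_v(x)>r(x)/2$. By \eqref{eq:valley} and Markov's inequality, any fixed $x$ is $v$-good with probability at most $2^{14}/d^2\leq1/4$. If $x$ is not $v$-good, then
\begin{align}
g_v(x)-g_v(v)=r(x)-h_v(x)\geq1/(2d)\,.\label{eq:bad}
\end{align}

\paragraph{Step 2: The class}
Let
\begin{align*}
p=\left\lfloor\frac{\log N}{6\log(2d)}\right\rfloor\geq1\,,\qquad T=\lfloor n/p\rfloor\geq d^4\,,\qquad a=\frac{2^{-10}d^2}{\sqrt T}\,.
\end{align*}
The contexts are uniform on $\{1,\ldots,p\}$. The models are $\mu(s,x)=1/2+ag_{v_s}(x)$, where each $v_s$ is either $0$ or a possible value of $v$. There are at most $N$ of them and they take values in $[1/4,3/4]$. Losses are Bernoulli. We use the prior under which the $v_s$ are independent, each equal to $0$ with probability $1/2$ and otherwise distributed as $v$.

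\paragraph{Step 3: The regret in one context}
Fix $s$ and condition on the sequence of contexts and on $(v_{s'})_{s'\neq s}$. Let $T_s$ be the smaller of $T$ and the number of visits to $s$, and let $y_1,\ldots,y_{T_s}$ be the actions at the first $T_s$ visits. Let $P_0$ and $P_v$ be the laws of the history up to the last of these visits when $v_s=0$ and when $v_s=v$.

If $P_0(\sum_i|y_i|^2)\geq T_s/d$, then the expected regret in context $s$ under $P_0$ is at least $aT_s/d$. Suppose instead that the reverse inequality holds. The relative entropy between Bernoulli laws with means in $[1/4,3/4]$ is at most six times the squared difference of the means. By the chain rule and \eqref{eq:valley},
\begin{align*}
\E_v\operatorname{KL}(P_0,P_v)\leq6a^2P_0\Big(\sum_i\E_vh_v(y_i)^2\Big)\leq\frac{12\cdot2^{12}a^2T}{d^4}\leq\frac18\,.
\end{align*}
By the inequalities of Pinsker and Jensen, the total variation distance between $P_0$ and $P_v$ is at most $1/4$ on average over $v$. Averaged over $v$, the expected fraction of the $y_i$ that are $v$-good is at most $1/4$ under $P_0$, and hence at most $1/2$ under $P_v$. By \eqref{eq:bad}, the average regret in context $s$ under $P_v$ is at least $aT_s/(4d)$. In either case the Bayesian regret in context $s$ is at least $aT_s/(8d)$.

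The number of visits to $s$ is binomial with mean in $[T,2T]$, so $\E T_s\geq T-\sqrt{2T}\geq T/2$. The total Bayesian regret is therefore at least
\begin{align*}
\frac{paT}{16d}=2^{-14}dp\sqrt T\geq2^{-14}d\sqrt{np/2}\,.
\end{align*}
Some model has at least this much regret, and $p\geq\log(N)/(12\log(2d))$. \qed

\section{Technical lemmas}\label{sec:technical}

Two facts about Gaussians remain to be proved.

\paragraph{Passing to a neighbour}
The first is that integrals under the neighbours of $\gamma$ are controlled by the $L^2(\gamma)$ norm, with no dependence on the dimension.

\begin{lemma}\label{lem:smooth}
Let $\gamma=\cN(m,A^2)$ and let $h:\R^d\to\R$ be measurable with at most linear growth. For $\theta=(u,U)\in\Theta$ and $Q=I+U$,
\begin{align}
\nabla_\theta\gamma_\theta(h)=\E\Big[h\big(m+A(u+QZ)\big)\,S_Q(Z)\Big]\,,\label{eq:score}
\end{align}
where $S_Q(Z)=\big(Q^{-1}Z,\ \sym(Q^{-1}(ZZ^\top-I))\big)$. Furthermore, $|\nabla_\theta\gamma_\theta(h)|\leq5\|h\|_\gamma$, and hence $|\gamma_\theta(h)-\gamma(h)|\leq\|h\|_\gamma/4$.
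\end{lemma}

\begin{proof}
After composing $h$ with an affine map we may take $m=0$ and $A=I$. Let $p_\theta$ be the density of $\cN(u,Q^2)$. The derivative of $\log p_\theta$ in a unit direction $(u',U')$, evaluated at the point $u+QZ$, is
\begin{align*}
S=\ip{Z,Q^{-1}u'}+\ip{Z,Q^{-1}U'Z}-\tr(Q^{-1}U')\,.
\end{align*}
Differentiating under the integral gives \eqref{eq:score}. Next,
\begin{align*}
\E S^2=|Q^{-1}u'|^2+2|\sym(Q^{-1}U')|^2\leq2(20/19)^2\,.
\end{align*}
Gaussian hypercontractivity \cite[Theorem 5.10]{Jan97} states that the $L^4$ norm of a polynomial of degree two in $Z$ is at most three times its $L^2$ norm. Thus $(\E S^4)^{1/4}\leq4.5$. Two applications of Cauchy--Schwarz show that
\begin{align*}
\left|\int hS\,p_\theta\right|\leq\|h\|_\gamma\left(\int S^2\frac{p_\theta^2}{p_0}\right)^{1/2}\leq4.5\,\|h\|_\gamma\left(\int\frac{p_\theta^3}{p_0^2}\right)^{1/4}\,.
\end{align*}
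In an eigenbasis of $Q$, with eigenvalues $q_i\in[19/20,21/20]$, the last integral factorises and
\begin{align*}
\log\int\frac{p_\theta^3}{p_0^2}=\sum_{i=1}^d\left(\psi(q_i)+\frac{3u_i^2}{3-2q_i^2}\right)\,,\qquad\psi(q)=-2\log q-\frac12\log(3-2q^2)\,.
\end{align*}
We have $\psi(1)=\psi'(1)=0$. On $[19/20,21/20]$ we also have $\psi''\leq20$ and $3/(3-2q^2)\leq4$. The sum is therefore at most $10|\theta|^2\leq1/40$, and $4.5\exp(1/160)\leq5$.
\end{proof}

\paragraph{The size of a tame Gaussian}
The second is that a Gaussian that stays close to $\cJ$ cannot be much wider than $\cK$.

\begin{lemma}\label{lem:tame}
If $\gamma=\cN(m,A^2)$ is tame, then $|m|\leq2D$, $A\preceq2DI$ and $H(\gamma)\geq0$. For every $f\in\cG$ and $\tau>0$, the function $\Phi_\tau(F,\cdot)$ is bounded below over all Gaussians.
\end{lemma}

\begin{proof}
Let $Y$ have law $\gamma$, and let $\alpha$ be the largest eigenvalue of $A$, with unit eigenvector $w$. Since $0\in\cJ$, we have $\E|Y|\leq D+\gamma(\delta)$. On the other hand, $\E|Y|\geq|m|$ and $\E|Y|\geq\E|\ip{w,Y}|\geq\alpha\sqrt{2/\pi}$. If $\gamma$ is tame, then $\E|Y|\leq3D/2$ because $D\geq2$, and the first claim follows. For any Gaussian, \eqref{eq:ext} gives
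\begin{align*}
\Phi_\tau(F,\gamma)\geq G\big(\alpha\sqrt{2/\pi}-D\big)+\tau d\log(2D/\alpha)\,,
\end{align*}
which is bounded below over $\alpha>0$.
\end{proof}

\section{Lipschitz extension}\label{sec:extension}

We now check the properties of the extension. They allow us to work with Lipschitz functions on $\R^d$, although the losses are only bounded and the actions must lie in $\cK$. For measurable $g:\cK\to[0,1]$, let $g^+=g\circ\Pi+G\delta$.

\begin{proposition}\label{prop:ext}
Let $f,\bar f\in\cG$ and let $g:\cK\to[0,1]$ be measurable. The extension $F$ is convex and $G$-Lipschitz, has a minimiser in $\cJ$, and satisfies \eqref{eq:ext}. For every tame Gaussian $\gamma$,
\begin{align*}
\|g^+-F\|_\gamma\leq\|g-f\|_{\Pi\gamma}+n^{-2}\qquad\text{and}\qquad\|\bar F-F\|_\gamma\leq\|\bar f-f\|_{\Pi\gamma}+n^{-2}\,.
\end{align*}
\end{proposition}

\begin{proof}
Every point within distance $1/n$ of $\cJ$ lies in $\cK$. For distinct $x,y\in\cJ$, let $z=y+(y-x)/(n|y-x|)\in\cK$. By convexity, $(f(y)-f(x))/|y-x|\leq n(f(z)-f(y))\leq n$, so $f$ is $n$-Lipschitz on $\cJ$. In particular, the minimum defining $F$ is attained. As an infimal convolution of a convex function with $G|\cdot|$, the function $F$ is convex and $G$-Lipschitz.

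For $x\in\cJ$ and $y\in\R^d$ we have $|\Pi y-x|\leq|y-x|$, and so $f(x)+G|y-x|\geq f(\Pi y)+(G-n)|y-x|$. Minimising over $x$, and taking $x=\Pi y$ for the upper bound,
\begin{align*}
f\circ\Pi+(G-n)\delta\leq F\leq f^+\,.
\end{align*}
Thus $F=f$ on $\cJ$ and $F\geq f\circ\Pi$, so $F$ is minimised on $\cJ$. Also $F\geq G\delta$ because $f\geq0$. Finally, $f((1-1/n)x)\leq f(x)+1/n$ for $x\in\cK$. This proves \eqref{eq:ext}.

The two lower bounds on $F$ show that $0\leq f^+-F\leq\min(1,n\delta)\leq\sqrt{n\delta}$, and the same holds for $\bar f$. Therefore $g^+-F$ is within $\sqrt{n\delta}$ of $(g-f)\circ\Pi$, and $\bar F-F$ is within $\sqrt{n\delta}$ of $(\bar f-f)\circ\Pi$. For tame $\gamma$ we have $\|\sqrt{n\delta}\|_\gamma\leq n^{-2}$.
\end{proof}

\appendix

\section{Computation}\label{app:comp}

We work with real arithmetic and exact Gaussian samples. Both procedures are instances of projected stochastic gradient descent, whose standard analysis we recall in a form that allows bias.

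\paragraph{Gradient descent}
Let $\varphi$ be convex and differentiable on a compact convex set $\Omega$ of diameter at most $\omega$, with minimiser $\theta_\star$. Suppose that at each $\theta\in\Omega$ we can sample a vector $V$ with $\E|V|^2\leq\Lambda^2$ and $|\E V-\nabla\varphi(\theta)|\leq\epsilon$. Run $T$ projected steps of size $\eta=\omega/(\Lambda\sqrt T)$. Let $\theta_i$ be the iterates, $V_i$ the samples, $\bar V_i$ their conditional means and $\bar\theta$ the average iterate. Expanding $|\theta_{i+1}-\theta_\star|^2$ and using convexity gives
\begin{align*}
\varphi(\bar\theta)-\varphi(\theta_\star)\leq\epsilon\omega+\frac{\omega^2}{2\eta T}+\frac\eta{2T}\sum_{i=1}^T|V_i|^2+\frac1T\sum_{i=1}^T\ip{\bar V_i-V_i,\theta_i-\theta_\star}\,.
\end{align*}
The final sum is a martingale, so the last three terms together have expected absolute value at most $2\omega\Lambda/\sqrt T$. By Markov's inequality, $T=\lceil16\omega^2\Lambda^2n^8\rceil$ steps ensure that with probability at least $1-n^{-2}$,
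\begin{align}
\varphi(\bar\theta)\leq\varphi(\theta_\star)+\epsilon\omega+n^{-2}/2\,.\label{eq:sgd}
\end{align}

\paragraph{Proof of Lemma~\ref{lem:step}}
Take $\Omega=\Theta$, $\omega=1/10$ and $\varphi(\theta)=\Phi_\tau(F,\gamma_\theta)$. This function is convex, since $F$ and $-\log\det$ are convex and $m+A(u+(I+U)Z)$ is affine in $\theta$. The procedure does not know $f$. With $Q=I+U$ and $Y=m+A(u+QZ)$, it uses
\begin{align*}
V=g^+(Y)\,S_Q(Z)-\tau(0,Q^{-1})
\end{align*}
and returns $\gamma_{\bar\theta}$. If $\gamma$ is tame, then Lemma~\ref{lem:tame} gives $0\leq g^+(Y)\leq1+G|Y|\leq1+3GD(1+|Z|)$, so $\Lambda$ can be taken to be a fixed polynomial in $n$, $d$ and $D$. By Lemma~\ref{lem:smooth} and Proposition~\ref{prop:ext}, the bias is at most
\begin{align*}
5\|g^+-F\|_\gamma\leq5\big(\|g-f\|_{\Pi\gamma}+n^{-2}\big)\,.
\end{align*}
Substituting this for $\epsilon$ in \eqref{eq:sgd} gives \eqref{eq:step}. \qed

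\paragraph{Efficiency in Theorem~\ref{thm:main}}
We must find Gaussians that satisfy \eqref{eq:nearmin}. Any such Gaussian is stable and tame, as shown in Section~\ref{sec:main}. By Lemmas~\ref{lem:key} and~\ref{lem:tame}, its parameters lie in
\begin{align*}
\Omega=\{(m,A):|m|\leq2D,\ \sigma I\preceq A\preceq2DI\}\,.
\end{align*}
The infimum in \eqref{eq:nearmin} is therefore the minimum over $\Omega$ of the convex function $\varphi(m,A)=\Phi_{\tau_j}(\bar F,\cN(m,A^2))$. Projection onto $\Omega$ amounts to rescaling $m$ and clipping the eigenvalues of $A$. By the calculation that gave \eqref{eq:score},
\begin{align*}
V=\bar F(m+AZ)\,S_A(Z)-\tau_j(0,A^{-1})
\end{align*}
is an unbiased estimate of $\nabla\varphi$. Since $1/\sigma=2n^{16}D$, both $\Lambda$ and $\omega$ are polynomial in $n$, $d$ and $D$.

Evaluating $\bar F$ means minimising a Lipschitz convex function over $\cJ$. The ellipsoid method does this to accuracy $\xi$ from function values in time polynomial in $d$ and $\log(nD/\xi)$ \cite[\S4.3]{GLS93}. An inverse polynomial $\xi$ makes $\epsilon\omega\leq n^{-2}/2$. As $n^{-2}\leq\kappa\tau_j/2$, inequality \eqref{eq:sgd} then implies \eqref{eq:nearmin}. A union bound over the $k+1\leq n$ temperatures shows that all the Gaussians are found with probability at least $1-1/n$. To sample from $\rho$, draw $j$ with probability $q_j$, draw a point from $\gamma_j$ and project it onto $\cJ$. \qed

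\end{document}
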